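\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\Z{\mathbb{Z}}
\def\Alt{\operatorname{Alt}}
\def\Sym{\operatorname{Sym}}
\def\e{\varepsilon}
\def\w{\omega}
\def\R{\mathcal{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Triangles of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that developability of triangles of finite groups is
undecidable, even when the edge groups are cyclic and the face group is
trivial.  Indeed no algorithm can tell the developable triangles from
those that collapse to the trivial group.  It is also undecidable
whether such a triangle embeds in a finite group.  It follows that the
classical embedding problem for amalgams has no algorithmic solution for
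three finite groups, although an amalgam of two always embeds.
\end{abstract}

\maketitle

Let $A=\langle x,y\rangle$, $B=\langle y,z\rangle$ and
$C=\langle z,x\rangle$ be finite groups, each with a chosen pair of
generators.  We assume that each of $x,y,z$ has the same order in the
two groups where it occurs, and that in each group the two generators
generate cyclic subgroups that meet trivially.  Our subject is the group
\begin{equation}
\label{eq-G}
G(A,B,C):=\bigl\langle x,y,z\bigm|
\hbox{the relations of $A$, of $B$ and of $C$}\bigr\rangle.
\end{equation}
It is the direct limit of a triangle of groups \cite{Stallings} with
vertex groups $A,B,C$, cyclic edge groups and trivial face group.  We
will call this a \emph{cyclic triangle}, and regard it as given by three
multiplication tables.  It is \emph{developable} if $A$, $B$ and $C$ all
inject into $G(A,B,C)$.

The problem of recognizing when groups with prescribed common subgroups
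fit inside one group goes back to B.~H. and H.~Neumann
\cite{NN,Essay}.  Two groups always do, and if they are finite then they
fit inside a finite group.  Three need not.  The main positive result is
the theorem of Gersten and Stallings \cite{Stallings} (see also Corson
\cite{Corson}) that nonspherical triangles are developable, and Chermak
\cite{Chermak} weakened its hypothesis.  Spherical triangles have been
treated one family at a time.  For example, Allcock \cite{Allcock} gave
an explicit criterion for a large class of triangles of Baumslag-Solitar
groups, extending Hirsch's example \cite{Higman} of a triangle whose
limit is trivial.  One would like a criterion that covers all triangles
of finite groups, or at least all the cyclic ones.  As far as we know it
has been open whether an effective one exists.  It does not:

\begin{theorem}
\label{thm-main}
There is no algorithm which, given a cyclic triangle of finite groups,
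decides whether it is developable.  This remains so if one is promised
that either the triangle is developable or $G(A,B,C)$ is trivial.
\end{theorem}

For Baumslag-Solitar triangles, \cite{Allcock} also describes the finite
quotients under mild conditions, whether or not developability is known.
Nothing of the kind is possible here:

\begin{theorem}
\label{thm-finite}
There is no algorithm which, given a cyclic triangle of finite groups,
decides whether $G(A,B,C)$ has a finite quotient into which $A$, $B$ and
$C$ all inject.
\end{theorem}

The Neumanns' notion of embedding is stricter than developability.  An
\emph{amalgam} is a union of groups, any two of which meet in a common
subgroup.  It \emph{embeds} in a group if there is an injective map from
the union to that group which is a homomorphism on each constituent.

\begin{corollary}
\label{cor-amalgam}
It is undecidable whether an amalgam of three finite groups embeds in a
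group, and also whether it embeds in a finite group.
\end{corollary}

Our edge groups have large squarefree order, and the proofs make heavy
use of this.  So the following is left open.

\begin{question}
Is developability decidable for cyclic triangles in which $x$, $y$ and
$z$ have prime order?
\end{question}

Undecidability was already known when the number of groups is not
bounded.  Evans \cite{Evans} related the embedding of finite partial
algebras to the word problem, and Slofstra \cite{Slofstra} proved
undecidability for groups defined by systems of elementary abelian
$2$-groups.  Our section~\ref{sec-involutions} is a simple variant of
the latter, included because we need it for finite quotients too.  Sapir
\cite{Sapir} and Jackson \cite{Jackson} proved undecidability for
amalgams of finite semigroups and rings, where two constituents already
cause trouble, and Bridson and Wilton \cite{BW-permutoids} proved it for
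finite developability of permutoids.  Triangles of finite groups were
also known to be complicated.  Brown \cite{Brown} realized Thompson's
simple group $V$ as the limit of one, and Hsu and Wise \cite{HW} proved
embedding theorems for nonpositively curved polygons of finite groups.
What is new here is the reduction to three groups, to cyclic edge groups,
and to total collapse.

The mechanism resembles one in \cite{Allcock}.  There, a conjugate of a power
of $x$ by an element of $\langle y,z\rangle$ is evaluated in two ways,
and comparing the answers gives one relation that destroys the triangle.
We arrange that $y$ and $z$ commute modulo the centralizer of $x$.  Then
such a conjugate can be evaluated either through $A$ or through $C$, and
doing this for many powers of $x$ makes the comparison yield a whole
presentation of our choosing.  The idea of building groups that collapse
exactly when a given word is trivial is that of Adian and Rabin
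\cite{Rabin}.

\section{Systems of Involutions}
\label{sec-involutions}

We write $g^h$ for $h^{-1}gh$.  A \emph{system} consists of finitely
many finite groups $R_j$, a finite set $E=\bigcup E_j$ of symbols, and
for each $e\in E_j$ an involution in $R_j$, also called $e$.  We require
that $E_j$ generate $R_j$.  A \emph{model} of the system in a group $M$
is a family of homomorphisms $R_j\to M$ that agree on common symbols.
It is \emph{faithful} if they are all injective, and \emph{finite} if
$M$ is finite.

\begin{lemma}
\label{lem-system}
From a finite presentation of a group $P$, and a word $w$ in its
generators, one can compute a system and an element $\mu\neq1$ of $R_1$
with the following properties.
\begin{enumerate}
\item
\label{item-faithful}
If $w\neq1$ in $P$ then the system has a faithful model.  If $w$
survives in a finite quotient of $P$ then it has a finite faithful
model.
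\item
\label{item-dies}
If $w=1$ in $P$ then $\mu$ dies in every model.  If $w$ dies in every
finite quotient of $P$ then $\mu$ dies in every finite model.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_r$ be the generators of $P$, and take letters
$a_0,\dots,a_{2r}$, which will stand for involutions.  Substituting
$a_{2i-1}a_{2i}$ for $g_i$ and $a_{2i}a_{2i-1}$ for $g_i^{-1}$, we
regard words in the $g_i^{\pm1}$ as positive words in these letters.
Let $\e$ be the positive word $a_0w^{-1}a_0w$, and let $\R$ consist of
$\e^2$ and the nonempty relators of $P$.  All these words have even
length${}\geq2$.  Set
$$
P'=\bigl\langle a_0,\dots,a_{2r}\bigm|
a_i^2=1\hbox{ for all $i$},\ v=1\hbox{ for all $v\in\R$}\bigr\rangle.
$$

The symbols of the system are $a_i$, $b_i$ (for $0\leq i\leq2r$), $\tau$,
and $\tau_{v,k}$ for each word $v=v_1\cdots v_\ell$ in $\R\cup\{\e\}$
and $0\leq k\leq\ell$.  Here $\tau_{v,0}$ is another name for $\tau$,
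and so is $\tau_{v,\ell}$ when $v\in\R$.  When $v=\e$ we write $\tau_\e$
for $\tau_{v,\ell}$.  The groups are:
\begin{itemize}
\item
$R_1=\langle\tau\rangle\times\langle\tau_\e\rangle$, in which we set
$\mu=\tau\tau_\e$;
\item
$\langle a_i\rangle\times\langle b_{i'}\rangle$, for all $i,i'$;
\item
for each $i$, the dihedral group of order $8$ generated by $\tau$ and
$a_i$, with $b_i=\tau a_i\tau$;
\item
for each $v$ and $1\leq k\leq\ell$, the dihedral group of order $8$
generated by $\tau_{v,k-1}$ and $v_k$, with
$\tau_{v,k}=v_k\tau_{v,k-1}v_k$.
\end{itemize}

\eqref{item-faithful}
Suppose $P$ acts on a set $\Delta$ and $w$ moves a point $\delta$.  Every
permutation is a product of two permutations of order${}\leq2$, as one
sees cycle by cycle.  So we may choose such permutations
$a_1,\dots,a_{2r}$ with $a_{2i-1}a_{2i}$ acting as $g_i$ does.  In
$(\Z/2)^\Delta\rtimes\Sym(\Delta)$, let $a_0$ be the nontrivial element
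of the $\delta$th factor.  Then $\e$ is the product of the nontrivial
elements of two different factors, so it has order $2$.  This defines a
homomorphism on $P'$, and there is another one sending every $a_i$ to
$-1$.  Using them together gives a quotient $\bar P$ of $P'$ in which
$\e$ and all the $a_i$ have order $2$.  It is finite if $\Delta$ is.

Let $M=(\bar P\times\bar P)\rtimes\langle\tau\rangle$, where $\tau$
exchanges the factors.  Send $a_i$ to $(a_i,1)$, $b_i$ to $(1,a_i)$, and
$\tau_{v,k}$ to the conjugate of $\tau$ by $(v_1\cdots v_k,1)$.  For any
involution $g\in\bar P$, the elements $\tau$ and $(g,1)$ generate a
dihedral group of order $8$.  The generating pair of each of our
dihedral groups is sent to a conjugate of such a pair.  Also $\tau_\e$
is sent to $(\e,\e)\tau$, which commutes with $\tau$ and differs from
it.  So this is a faithful model.

\eqref{item-dies}
Take any model, and let $H$ be the subgroup generated by the images of
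the $a_i$.  For $v\in\R$, the last family of dihedral groups gives
$\tau^v=\tau$.  So $v=v^\tau$.  But $v^\tau$ is a word in the $b_i$, so
it centralizes $H$.  Therefore $H/Z(H)$ is a quotient of $P'$, and
receives a homomorphism from $P$.  Under either hypothesis $w$ dies in
$H/Z(H)$.  Then $w$ commutes with $a_0$, so $\e=1$ in $H$.  Hence
$\tau_\e=\tau^\e=\tau$ and $\mu=1$.
\end{proof}

\section{Relatively Prime Generators}
\label{sec-coprime}

Next we turn a system into a cyclic triangle.  The plan is to lay the
system out in a table, with a row for each group and a column for each
symbol.  The element $x$ will hold all the entries at once, $y$ will
move them along the rows, and $z$ will move them along the columns.  In
order to recover the entries as powers of $x$, we must first replace the
involutions by elements of relatively prime orders.

We use Jordan's theorem in the following form: a transitive group of
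degree $N$ that contains a $p$-cycle, for a prime $p$ with
$N/2<p\leq N-3$, contains $\Alt(N)$.  (Such a group is primitive, so
\cite[theorem~3.3E]{DM} applies.)  Put $L=\Alt(N)$.  For any group $R$
let $R\wr L=R^N\rtimes L$, and for $r\in R$ write $\hat r$ for
$(r,r,1,\dots,1)\in R^N$.  Note that $r\mapsto\hat r$ is an injective
homomorphism.

\begin{lemma}
\label{lem-three-primes}
Let $e$ be an involution and $p_0,p_1,p_2$ odd primes in the interval
$(N/2,N-3]$.  Then $\langle e\rangle\wr L$ has elements of orders
$p_0,p_1,p_2$ which generate a subgroup containing $\hat e$.
\end{lemma}

\begin{proof}
For the first two take the cycles $(1,\dots,p_0)$ and
$(N-p_1+1,\dots,N)$.  They generate a transitive group, hence all of
$L$.  Let $e_i$ be the copy of $e$ in the $i$th coordinate, let
$c=(1,\dots,p_2)$, and take $c^{e_1}$ for the third element.  Then
$c^{-1}c^{e_1}=e_ie_1$ for some $i\neq1$, and this is conjugate to
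$\hat e$ under $L$.
\end{proof}

Now fix a system and $\mu\in R_1$ as in lemma~\ref{lem-system}.  Choose
a prime $n>7$ that exceeds both the number of groups and the number of
symbols, and label the groups and the symbols by residues modulo $n$.
For unused labels we take $R_j=1$, $E_j=\emptyset$ and
$\langle e\rangle=1$.  Let
$$
K=\Z/n\times\Z/n\times\Z/3.
$$
We call $\w=(j,e,k)\in K$ a \emph{cell}, in row $j$ and column $e$, and
say that it is \emph{occupied} if $e\in E_j$.  The number of primes in
$(N/2,N-3]$ tends to infinity with $N$, so for suitable $N$ we can
assign different odd primes from this interval to the occupied cells.
For each $j$ and $e\in E_j$, lemma~\ref{lem-three-primes} provides
$$
d_{(j,e,0)},\ d_{(j,e,1)},\ d_{(j,e,2)}\ \in\
\langle e\rangle\wr L\ \subseteq\ R_j\wr L,
$$
having the assigned orders and generating a group that contains
$\hat e$.  We set $d_\w=1$ if $\w$ is unoccupied.

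The first vertex group is $B=K\times\Alt(8)$, with
$$
y=\bigl((0,1,1),\,(12345)(678)\bigr),\qquad
z=\bigl((1,0,1),\,(2345678)\bigr).
$$
These have orders $15n$ and $21n$.  The images in $K$ of
$\langle y\rangle$ and $\langle z\rangle$ consist of all $(0,*,*)$ and
all $(*,0,*)$ respectively.  By Jordan's theorem,
\begin{equation}
\label{eq-kernel}
\langle y^{3n},z^{3n}\rangle=\Alt(8)=\ker(B\to K).
\end{equation}
So $y$ and $z$ generate $B$.  If $y^i\in\langle z\rangle$ then the
$\Alt(8)$ component shows that $15\mid i$, and the middle coordinate of
$K$ shows that $n\mid i$.  So $\langle y\rangle\cap\langle z\rangle=1$;
this is the only purpose of the factor $\Alt(8)$.

For the other two vertex groups we form the products
$$
\Pi_A=\prod_{(j,e,k)\in K}R_j\wr L
\qquad\hbox{and}\qquad
\Pi_C=\prod_{(j,e,k)\in K}\langle e\rangle\wr L.
$$
Let $y$ act on $\Pi_A$ by moving the entry in each cell $\w$ to the cell
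$\w+(0,1,1)$.  This makes sense because the factor depends only on the
row.  Similarly let $z$ act on $\Pi_C$ by translation by $(1,0,1)$.  In
both products let $x$ be the element $(d_\w)_{\w\in K}$, and define
$$
A=\langle x,y\rangle\subseteq\Pi_A\rtimes\langle y\rangle,\qquad
C=\langle z,x\rangle\subseteq\Pi_C\rtimes\langle z\rangle.
$$
Then $(A,B,C)$ is a cyclic triangle, and it is computable from the
system.  We write $G$ for $G(A,B,C)$.  Since the $d_\w$ have relatively
prime orders, for each cell $\w$ there is a power $x_\w$ of $x$ with
entry $d_\w$ in that cell and $1$ elsewhere.  The same exponent works in
$A$ and in $C$, so $x_\w$ is a well-defined element of $G$.

\begin{lemma}
\label{lem-embed}
If the system has a faithful model in $M$, then there is a homomorphism
$$
G\to W:=(M\wr L)^K\rtimes B
$$
which is injective on $A$, $B$ and $C$.  In $W$ we have
$A\cap B=\langle y\rangle$.
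\end{lemma}

\begin{proof}
Here $B$ acts on the cells through $K$, by translation.  The model
embeds $\Pi_A$ and $\Pi_C$ in $(M\wr L)^K$, compatibly with the actions
of $y$ and $z$, and the two versions of $x$ have the same image.  The
last claim holds because $A$ lies in
$(M\wr L)^K\rtimes\langle y\rangle$.
\end{proof}

The converse is where the two evaluations come in.

\begin{lemma}
\label{lem-two-ways}
The system has a model in $G$, under which the image of $\mu$ is
conjugate to the image of a nontrivial element $\mu_A$ of $A\cap\Pi_A$.
\end{lemma}

\begin{proof}
The element $x$ commutes with $y^{3n}$ in $A$ and with $z^{3n}$ in $C$.
By \eqref{eq-kernel} it therefore commutes in $G$ with the kernel of
$B\to K$.  So the conjugate of $x_\w$ by an element of $B$ depends only
on that element's image in $K$.  Let $\delta_\w\in G$ be the conjugate
of $x_\w$ by any element of $B$ with image $-\w$.  For $\w=(j,e,k)$ we
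evaluate it using each of the decompositions
$$
-\w=(0,-e,-k)+(-j,0,0)=(-j,0,-k)+(0,-e,0).
$$

For the first, fix $j$ and fix $g\in B$ with image $(-j,0,0)$.
Conjugating $x_\w$ by a power of $y$ with image $(0,-e,-k)$ is a
calculation in $A$.  The result is the element of $\Pi_A$ with entry
$d_\w$ in the cell $(j,0,0)$ and $1$ elsewhere, and $\delta_\w$ is its
conjugate by $g$.  Neither this cell nor $g$ depends on $e$ or $k$.
Therefore $d_\w\mapsto\delta_\w$, for $\w$ in row $j$, extends to a
homomorphism
$$
\rho_j:\bigl\langle d_\w\bigm|\hbox{$\w$ in row $j$}\bigr\rangle\to G,
$$
whose domain is a subgroup of $R_j\wr L$.

For the second, fix $e$.  Conjugating $x_\w$ by a power of $z$ with
image $(-j,0,-k)$ is a calculation in $C$, which moves $d_\w$ to the
cell $(0,e,0)$.  In the same way it follows that
$d_\w\mapsto\delta_\w$, for $\w$ in column $e$, extends to a
homomorphism
$$
\sigma_e:\bigl\langle d_\w\bigm|\hbox{$\w$ in column $e$}\bigr\rangle
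\to G,
$$
whose domain is a subgroup of $\langle e\rangle\wr L$.

If $e\in E_j$ then $\rho_j$ and $\sigma_e$ agree on the three elements
$d_{(j,e,k)}$, hence on $\hat e$.  Thus $\rho_j(\hat e)=\sigma_e(\hat e)$
is independent of $j$.  Since $E_j$ generates $R_j$, the domain of
$\rho_j$ contains $\hat r$ for every $r\in R_j$, and the maps
$r\mapsto\rho_j(\hat r)$ form a model.  Finally, let $\mu_A$ have entry
$\hat\mu$ in the cell $(1,0,0)$ and $1$ elsewhere.  It lies in $A$, and
its image in $G$ is conjugate to $\rho_1(\hat\mu)$ by the construction
of $\rho_1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-finite}]
Given $P$ and $w$, construct the system and then the triangle.  If $w$
survives in a finite quotient of $P$, then there is a finite faithful
model, and the group $W$ of lemma~\ref{lem-embed} is finite.  If $w$
survives in no finite quotient, then by
lemmas~\ref{lem-system}\eqref{item-dies} and~\ref{lem-two-ways} the
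element $\mu_A$ dies in every finite quotient of $G$.  So an algorithm as
in the theorem would decide whether $w$ survives in a finite quotient of
$P$.  Applying it to each generator of $P$ would decide whether $P$ has
a nontrivial finite quotient.  Bridson and Wilton \cite{BW} proved that
no algorithm does this for all finite presentations.
\end{proof}

\begin{remark}
The limit of a developable cyclic triangle can have unsolvable word
problem.  Take $P$ with unsolvable word problem and $w\neq1$, and use
$\Delta=P$ in the proof of lemma~\ref{lem-system}.  For a word $v$ in
the generators of $P$, consider $[a_0,v]$ in the model in $G$.  If $v=1$
in $P$ then this commutator is trivial, as in the proof of
lemma~\ref{lem-system}\eqref{item-dies}.  Otherwise $v$ moves $\delta$,
so $[a_0,v]\neq1$ in $M$.  The map $G\to W$ sends $\rho_j(\hat r)$ to
the element with entry $\hat r$ in the cell $0$, so the commutator is
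then nontrivial in $G$.
\end{remark}

\section{Collapse to the Trivial Group}
\label{sec-trivial}

When $w=1$ the triangle just constructed is not developable, but its
limit still maps onto $B$.  To finish the proof of
theorem~\ref{thm-main} we enlarge $A$ and $B$ so that the loss of
$\mu_A$ spreads to all three generators.

To see that this does no harm when $w\neq1$, we use the theorem of
Gersten and Stallings \cite{Stallings}.  Consider any triangle of
groups, not necessarily finite, with face group $Y$.  At a vertex group
$V$ with edge groups $F$ and $F'$, the \emph{angle} is $2\pi/\ell$, where
$\ell$ is the least length of a nontrivial element in the kernel of
$F*_YF'\to V$.  (It is $0$ if the kernel is trivial.)  A shortest such
element is cyclically reduced, so $\ell$ is even.  The theorem says that
if the three angles have sum${}\leq\pi$, then the vertex groups inject
into the direct limit.

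\begin{lemma}
\label{lem-flower}
Let $F$ be a finite group and $Y$ a proper subgroup.  Let $\Phi$ be the
set got from $F/Y\times\Z/7$ by identifying all the points $(\gamma,0)$.
Let $F$ act on $\Phi$ by left multiplication on the first coordinate,
and let $u$ be the $7$-cycle $(Y,s)\mapsto(Y,s+1)$.  Then
\begin{enumerate}
\item
\label{item-alt}
$F$ acts by even permutations, $Y$ commutes with $u$, and the
$F$-conjugates of $u$ generate $\Alt(\Phi)$;
\item
\label{item-girth}
if $1\leq k\leq3$, $f_1,\dots,f_k\in F-Y$, and $i_1,\dots,i_k$ are
nonzero modulo $7$, then $u^{i_1}f_1\cdots u^{i_k}f_k$ acts nontrivially
on $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{item-alt}
As an $F$-set, $\Phi$ is a fixed point together with six copies of
$F/Y$, so $F$ acts evenly.  Also $Y$ fixes every point moved by $u$.  The
conjugates of $u$ are the cycles
$u_\gamma:(\gamma,s)\mapsto(\gamma,s+1)$, for $\gamma\in F/Y$.  The
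supports of two of them meet only in the fixed point, so the commutators
of their nontrivial powers are $3$-cycles through that point.  The
supports of these $3$-cycles cover $\Phi$ and have a point in common, so
they generate $\Alt(\Phi)$.

\eqref{item-girth}
The permutation equals
$u_{\gamma_1}^{i_1}\cdots u_{\gamma_k}^{i_k}f$, where
$f=f_1\cdots f_k$ and $\gamma_m=f_1\cdots f_{m-1}Y$.  Consecutive
$\gamma_m$ are different and $k\leq3$, so some $\gamma_m$ occurs only
once.  Choose $s$ with $s$ and $s+i_m$ both nonzero.  The product of the
cycles sends $(\gamma_m,s)$ to $(\gamma_m,s+i_m)$.  Since $f^{-1}$
preserves second coordinates, this product is not $f^{-1}$.
\end{proof}

Return to the triangle of section~\ref{sec-coprime}, and put
$Y=\langle y\rangle$.  Write $y=y_3y_5y_n$, where the factors are powers
of $y$ whose orders are given by the subscripts.  We need the kernels of
the actions of $A$ on $A/Y$ and of $B$ on $B/Y$.  Each is the largest
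subgroup of $Y$ that is normal in the group concerned, so it is
generated by some of $y_3,y_5,y_n$.

In $A$ we have
$$
A=A_0\times\langle y_5\rangle,\qquad A_0=\langle x,y_3,y_n\rangle
\supseteq A\cap\Pi_A.
$$
A subgroup of $Y$ that is normal in $A$ centralizes $A\cap\Pi_A$, while
$y_3$ and $y_n$ move the cells.  So the kernel is $\langle y_5\rangle$.
In $B$ we have
$$
B=B_0\times\langle y_n\rangle,\qquad
B_0=\{(*,0,*)\}\times\Alt(8)\supseteq\langle z,y_3,y_5\rangle.
$$
Since $y_3$ and $y_5$ have nontrivial components in the simple group
$\Alt(8)$, the kernel is $\langle y_n\rangle$.

Apply lemma~\ref{lem-flower} to $Y\subset A$ and $Y\subset B$, getting
sets $\Phi_A$ and $\Phi_B$.  By the above, $A_0$ and $B_0$ act
faithfully on them.  So $A$ and $B$ are subgroups of
$$
A^+=\Alt(\Phi_A)\times\langle y_5\rangle
\qquad\hbox{and}\qquad
B^+=\Alt(\Phi_B)\times\langle y_n\rangle,
$$
with $A_0$ and $B_0$ lying in the first factors.  In each of $A^+$ and
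$B^+$, write $u$ for the $7$-cycle in the first factor and set $y^+=yu$.
This has order $105n$ in both groups, and it generates
$Y^+=Y\times\langle u\rangle$.  By
lemma~\ref{lem-flower}\eqref{item-alt} we have
$A^+=\langle x,y^+\rangle$ and $B^+=\langle y^+,z\rangle$.  The case
$k=1$ of lemma~\ref{lem-flower}\eqref{item-girth} shows that $Y^+$ meets
each of $A$ and $B$ only in $Y$, so it meets $\langle x\rangle$ and
$\langle z\rangle$ trivially.  Thus $(A^+,B^+,C)$ is a cyclic triangle,
with generators $x,y^+,z$.  We write $G^+$ for its limit.

\begin{proof}[Proof of theorem~\ref{thm-main}]
By the Novikov-Boone theorem there is a finitely presented group $P$
with unsolvable word problem.  From a word $w$ we can compute
$(A^+,B^+,C)$.  So it suffices to show that $G^+$ is trivial if $w=1$,
and that the triangle is developable if $w\neq1$.

Suppose $w=1$.  By lemmas~\ref{lem-system}\eqref{item-dies}
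and~\ref{lem-two-ways}, $\mu_A$ dies in $G$.  Since the inclusions of
the vertex groups induce a homomorphism $G\to G^+$, it dies in $G^+$
too.  It is a nontrivial element of $A_0$, so the simple group
$\Alt(\Phi_A)$ dies, and with it $x$, $y_3$, $y_n$ and $u$.  But $u$ is
also a nontrivial element of the simple group $\Alt(\Phi_B)$.  So this
group dies, and with it $y_5$ and $z$.  Therefore $G^+=1$.

Suppose $w\neq1$.  Lemmas~\ref{lem-system}\eqref{item-faithful}
and~\ref{lem-embed} provide a group $W$ containing $A$, $B$ and $C$.
Consider the auxiliary triangle with vertex groups $W$, $A^+$ and $B^+$,
edge groups
$$
A\subseteq W,A^+,\qquad B\subseteq W,B^+,\qquad Y^+\subseteq A^+,B^+,
$$
and face group $Y$.  Since $A\cap B=Y$ in $W$, the angle at $W$ is at
most $\pi/2$.  A cyclically reduced element of $A*_YY^+$ of length $2k$
is conjugate to one of the form $u^{i_1}f_1\cdots u^{i_k}f_k$, with the
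$f$'s in $A-Y$ and the exponents nonzero modulo $7$.  So
lemma~\ref{lem-flower}\eqref{item-girth} shows that the angle at $A^+$
is at most $\pi/4$, and the same holds at $B^+$.  The angle sum is at
most $\pi$, so $W$, $A^+$ and $B^+$ inject into the limit of the
auxiliary triangle.  This limit contains $A^+$, $B^+$ and
$C\subseteq W$, with the two copies of each of $x$, $y^+$ and $z$
identified.  So it receives a homomorphism from $G^+$ that is injective
on all three vertex groups.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor-amalgam}]
Given a cyclic triangle $(A,B,C)$, there are finitely many amalgams of
$A$, $B$ and $C$ in which the two copies of each of $x,y,z$ are
identified, and they can be listed.  If the vertex groups inject into a
quotient of $G(A,B,C)$, then their images form one of these amalgams.
Conversely, an embedding of one of these amalgams in a group gives a
homomorphism from $G(A,B,C)$ to that group which is injective on the
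vertex groups.  So an algorithm for either problem in the corollary
would contradict theorem~\ref{thm-main} or theorem~\ref{thm-finite}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Allcock}
D. Allcock, Triangles of Baumslag-Solitar groups, \emph{Canad. J. Math.}
\textbf{64} (2012) 241--253; arXiv:0808.0934.

\bibitem{BW}
M. R. Bridson and H. Wilton, The triviality problem for profinite
completions, \emph{Invent. Math.} \textbf{202} (2015) 839--874.

\bibitem{BW-permutoids}
M. R. Bridson and H. Wilton, Undecidability and the developability of
permutoids and rigid pseudogroups, \emph{Forum Math. Sigma} \textbf{5}
(2017) e10.

\bibitem{Brown}
K. S. Brown, The geometry of finitely presented infinite simple groups,
in \emph{Algorithms and Classification in Combinatorial Group Theory},
MSRI Publ. 23, Springer, 1992, 121--136.

\bibitem{Chermak}
A. Chermak, Triangles of groups, \emph{Trans. Amer. Math. Soc.}
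\textbf{347} (1995) 4533--4558.

\bibitem{Corson}
J. M. Corson, Complexes of groups, \emph{Proc. London Math. Soc.}
\textbf{65} (1992) 199--224.

\bibitem{DM}
J. D. Dixon and B. Mortimer, \emph{Permutation Groups}, Springer, 1996.

\bibitem{Evans}
T. Evans, Embeddability and the word problem, \emph{J. London Math.
Soc.} \textbf{28} (1953) 76--80.

\bibitem{Higman}
G. Higman, A finitely generated infinite simple group, \emph{J. London
Math. Soc.} \textbf{26} (1951) 61--64.

\bibitem{HW}
T. Hsu and D. T. Wise, Embedding theorems for non-positively curved
polygons of finite groups, \emph{J. Pure Appl. Algebra} \textbf{123}
(1998) 201--221.

\bibitem{Jackson}
M. Jackson, The embeddability of ring and semigroup amalgams is
undecidable, \emph{J. Austral. Math. Soc.} \textbf{69} (2000) 272--286.

\bibitem{Essay}
B. H. Neumann, An essay on free products of groups with amalgamations,
\emph{Philos. Trans. Roy. Soc. London Ser. A} \textbf{246} (1954)
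503--554.

\bibitem{NN}
B. H. Neumann and H. Neumann, A contribution to the embedding theory of
group amalgams, \emph{Proc. London Math. Soc.} \textbf{3} (1953)
243--256.

\bibitem{Rabin}
M. O. Rabin, Recursive unsolvability of group theoretic problems,
\emph{Ann. of Math.} \textbf{67} (1958) 172--194.

\bibitem{Sapir}
M. V. Sapir, Algorithmic problems for amalgams of finite semigroups,
\emph{J. Algebra} \textbf{229} (2000) 514--531.

\bibitem{Slofstra}
W. Slofstra, Tsirelson's problem and an embedding theorem for groups
arising from non-local games, \emph{J. Amer. Math. Soc.} \textbf{33}
(2020) 1--56.

\bibitem{Stallings}
J. R. Stallings, Non-positively curved triangles of finite groups, in
\emph{Group Theory from a Geometrical Viewpoint (Trieste, 1990)}, World
Scientific, 1991, 491--503.

\end{thebibliography}

\end{document}
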